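\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\UU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pf}{\medskip\noindent{\bf Proof: }}
\newcommand{\claim}[1]{\bigskip\noindent{\bf Claim #1:}}
\newcommand{\qed}{\hfill$\blacksquare$\bigskip}

\begin{document}
\title{$L^2$-Indices and a Van de Ven Theorem\\ in Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

In this note we show that, for a large class of projective manifolds of any dimension, the Kodaira dimension depends only on the homotopy type. A complex projective manifold $X$ is {\sl minimal} if $K_X$ is nef. We call $X$ {\sl generically aspherical} if it carries a nef and big real $(1,1)$-class which vanishes on $\pi_2(X)$. This holds whenever $X$ has a holomorphic map, generically finite onto its image, to a K\"ahler manifold with $\pi_2=0$. The target may be, for instance, an abelian variety, a quotient of a bounded symmetric domain, or a moduli space of curves with level structure.

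\begin{thm}
Two minimal, generically aspherical projective manifolds which are homotopy equivalent have the same Kodaira dimension.
\end{thm}

The fundamental group need not be linear or residually finite, and the manifolds may contain rational curves.

For surfaces the Kodaira dimension is a diffeomorphism invariant. This was Van de Ven's conjecture, proved by Friedman and Qin [FQ] and, with Seiberg--Witten theory, by Okonek and Teleman [OT]. It fails for threefolds [R]. Homotopy invariance fails already for minimal surfaces, as Kodaira's homotopy K3 surfaces show [Kd], so our second hypothesis cannot be omitted. We have not been able to remove the minimality hypothesis. Nor do we settle whether the Kodaira dimension of an arbitrary projective manifold is a symplectic deformation invariant [Wu, Question 1.1].

A K\"ahler class vanishing on $\pi_2$ excludes rational curves, and so implies minimality by Mori's theorem. Hence:

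\begin{cor}
The Kodaira dimension is a homotopy invariant of projective manifolds which have a K\"ahler class vanishing on $\pi_2$. If the Hurewicz map $\pi_2(X)\to H_2(X,\Q)$ of a projective manifold $X$ is zero, then every projective manifold homotopy equivalent to $X$ has Kodaira dimension $\kappa(X)$.
\end{cor}

The main point is the following topological bound.

\begin{thm}
Let $X$ be a minimal, generically aspherical projective manifold of dimension $n$, and put $\pi=\pi_1(X)$. Suppose that $X$ is homotopy equivalent to the total space of a fibration over a connected CW complex $B$, whose fibre is a real torus $T$ of dimension $r$. Suppose also that $A=\pi_1(T)$ injects into $\pi$, that $V=A\otimes\R$ is a semisimple $\pi$-module, and that some class $u\in H^1(\pi,V)$ restricts to the inclusion $A\to V$. Then $\kappa(X)\le n-r/2$.
\end{thm}

The closest earlier results are those of Chen and Hacon [CH], who determine the Kodaira dimension in maximal Albanese dimension from cohomology twisted by characters, and of Popa and Schnell [PS], who bound it using holomorphic $1$-forms without zeros. Topological hypotheses do not produce such forms in general [CKSW], and in Theorem 3 there may be no $1$-forms at all. We work with infinite dimensional unitary representations instead. That normal abelian subgroups kill $L^2$-cohomology is a familiar principle [CG]. The twisting by line bundles of small curvature in Claim 4 is Gromov's version of an idea of Vafa and Witten [G].

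Theorem 3 will be combined with a biregular form of a theorem of Koll\'ar [Ko]:

\begin{prop}
A minimal, generically aspherical projective manifold $X$ has a finite \'etale cover which is an abelian scheme over a projective manifold of dimension $\kappa(X)$.
\end{prop}

Its proof uses the abundance theorem, which says that a nef canonical bundle is semiample, from the recent preprints [OAI], [HJL]. Theorem 3 does not depend on abundance.

\pf (of Theorem 1) Let $X$ and $X'$ be the two manifolds, and let $n$ be their dimension. After passing to corresponding finite covers, $X'$ is an abelian scheme with fibres of real dimension $r=2(n-\kappa(X'))$. Because of the zero section, $\pi_1(X')$ is a semidirect product of the fibre lattice $A$ and the fundamental group of the base. The projection to $A$ is a cocycle which defines $u$. The monodromy is semisimple by [D, 4.2.6]. Theorem 3 therefore gives $\kappa(X)\le\kappa(X')$, and we conclude by symmetry. \qed

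\pf (of Theorem 3) We may assume $r>0$. Put $Q=\pi/A=\pi_1(B)$, and let $\Gamma$ and $\pi^0$ be the image and the kernel of $\pi\to GL(A)$. Then $A$ is central in $\pi^0$. Replacing $B$ by a finite cover, we arrange that $\Gamma$ is torsion free and that its Zariski closure $G$ is connected. The group $G$ is reductive, since $V$ is semisimple.

We shall use two properties of the fibration. For a finite dimensional local system $W$ on $B$, the classes $u^q\in H^q(X,\Lambda^qV)$ give a Leray--Hirsch decomposition
\begin{equation}
H^j(X,W)=\bigoplus_{q=0}^r H^{j-q}(B,W\otimes\Lambda^qV^*).
\end{equation}
Looking at $q=r$, we see that $H^p(B,W)=0$ for all such $W$ and all $p>2n-r$.

Next, let $U$ be a complex $\pi$-module which, under some subgroup of $A$, is a finite sum of eigenspaces for non-trivial characters. Some element of $\C[A]$ of augmentation $1$ then annihilates $U$. So $H^*(A,U)=0$, and the spectral sequence of the fibration gives
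\begin{equation}
H^*(X,U)=0 .
\end{equation}

\claim 1 Every irreducible summand $W$ of $V_\C$ underlies a polarized complex variation of Hodge structure on $X$ of the form $W=W^{P-1}\oplus W^P$, where one summand may be zero.
\bigskip

We use Simpson's correspondence [S]. Let $(E,\theta)$ be the Higgs bundle of $W$. For $|t|=1$ let $W_t$ be the local system of $(E,t\theta)$. These form a continuous family of irreducible representations, and
$$h^1(X,W_t)=h^1(X,W)\ne0 .$$
Since $A$ is normal and abelian, $W_t$ is a sum of eigenspaces for mutually conjugate characters of $A$. By (2) these characters are trivial. So $W_t$ is a $Q$-module, and (1) gives
$$h^1(X,W_t)=h^1(Q,W_t)+\dim\Hom_Q(V_\C,W_t).$$
The first term on the right is upper semicontinuous in $t$, and the second is positive at $t=1$. Hence $W_t$ is a summand of $V_\C$ for all $t$ near $1$. There are only finitely many such summands up to isomorphism, so $(E,\theta)\cong(E,t\theta)$ for some $t$ of infinite order. By [S, Lemma 4.1 and Corollary 4.2], $W$ is a polarized complex variation of Hodge structure.

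Now $H^1(X,W)$ is spanned by {\sl pure} classes, that is, classes represented for some $P$ by a closed form in $\cA^{1,0}(W^{P-1})\oplus\cA^{0,1}(W^P)$ (see [Z, \S2]). Some pure class $w$ has non-zero restriction to $A$. This restriction is an equivariant map $V_\C\to W$, hence surjective. If $\ell$ is the rank of $W$, it follows that $w^\ell\in H^\ell(X,\det W)$ is non-zero on $T$. But $w^\ell$ is represented by a form with values in $\Lambda^\ell(W^{P-1}\oplus W^P)$. Thus $W=W^{P-1}\oplus W^P$, as claimed.

\bigskip
In particular every $W$ preserves a non-degenerate Hermitian form. The values of $\det W$ on $\Gamma$ are thus algebraic integers all of whose conjugates have modulus one, so they are roots of unity. As $\Gamma$ is finitely generated and $G$ is connected, $\det W$ is trivial. Hence $G$ has finite centre and is semisimple.

The period domain of each $W$ is a bounded symmetric domain or a point. Let $D\subset\C^N$ be the product of these domains. The group $\Gamma$ is discrete and torsion free, so it acts freely and properly on $D$. If $X^0\to X$ is the cover with fundamental group $\pi^0$, the period map
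$$\Phi:X^0\longrightarrow D$$
is holomorphic, $\Gamma$-equivariant and proper.

Let $X\to S\to\Gamma\backslash D$ be the Stein factorization, and put $k=\dim S$, $m=n-k$. Choose a dense Zariski open set of the image over which $S$ is smooth, $X\to S$ is a submersion, and $S\to\Gamma\backslash D$ is an immersion. Fix $z\in D$ above this set and a connected component $F$ of $\Phi^{-1}(z)$. All such components are fibres of one smooth fibre bundle with connected base. Therefore $F$ is isotopic in $X^0$ to $\gamma F$ for each $\gamma\in\Gamma$. Let $\eta$ be the given nef and big class. We choose $z$ general enough for $\eta|_F$ to be big.

Let $\UU$ be a unitary local system of Hilbert spaces on a compact K\"ahler manifold $M$. We call $\UU$ {\sl acyclic} if it satisfies the following equivalent conditions:
\begin{itemize}
\item[(a)] $H^*(M,\UU)=0$;
\item[(b)] the Laplacian on $\UU$-valued $L^2$-forms has a bounded inverse;
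\item[(c)] $H^q(M,\Omega^p\otimes\UU)=0$ for all $p,q$.
\end{itemize}
Here $\Omega^p\otimes\UU$ is the sheaf of holomorphic $\UU$-valued forms, and cohomology is unreduced. To see the equivalence, note that the $L^2$-forms with $L^2$ differential give a fine resolution of $\UU$, and that an exact Hilbert complex has invertible Laplacian. So (a) implies (b). The K\"ahler identities and elliptic regularity show that (b) implies (c). The holomorphic Poincar\'e lemma shows that (c) implies (a). Condition (a) also says that the combinatorial Laplacian of a triangulation acts invertibly. This Laplacian is a self-adjoint matrix over the group ring.

\claim 2 Let $\UU$ be a unitary representation of $\pi^0$, and let $\UU'$ be the induced unitary representation of $\pi$. If $\UU'$ is acyclic on $X$, then $\UU$ is acyclic on $F$.
\bigskip

The fibre of $\UU'$ at $x\in X$ is the Hilbert sum of the fibres of $\UU$ at the points of $X^0$ above $x$. The coordinates $g_1,\dots,g_N$ of $g=\Phi-z$ are bounded holomorphic functions on $X^0$. They therefore act as commuting holomorphic endomorphisms of $\UU'$. Consider their Koszul complex on $\Omega_X^p\otimes\UU'$. By (c), its hypercohomology vanishes.

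We compute its homology sheaves $\mathcal H_j$. Since $\Phi$ is proper, only finitely many points above $x$ lie in $\Phi^{-1}(z)$, and $|g|$ is bounded away from zero at the others. Divide these others into $N$ families, with $|g_i|$ bounded below on the $i$-th one. On the corresponding summand of $\UU'$ the operator $g_i$ is invertible near $x$, so this summand has no Koszul homology.

A neighbourhood of $\Phi^{-1}(z)$ maps injectively to $X$. Near each component of $\Phi^{-1}(z)$, the vector $g$ is an invertible holomorphic matrix times $(y_1,\dots,y_k,0,\dots,0)$, where the $y_i$ are local coordinates on $S$. Hence $\mathcal H_j$ is a sum of $\binom{N-k}{j}$ copies of
$$\mathcal F=(\Omega^p_X\otimes\UU)|_{\Phi^{-1}(z)} .$$
If $\mathcal F$ had cohomology, then for the largest $q$ with $H^q(\mathcal F)\neq0$ the term $H^q(\mathcal H_0)$ would survive in the hypercohomology spectral sequence. So $H^*(\mathcal F)=0$.

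The conormal bundle of $F$ is trivial. Thus the kernel of $\Omega^p_X|_F\to\Omega^p_F$ is an iterated extension of copies of the $\Omega^i_F$ with $i<p$. Induction on $p$ gives (c) on $F$, and Claim 2 follows.

\claim 3 There is a basis $v_1,\dots,v_r$ of $V$, contained in $A$, such that every unitary representation of $\pi^0$ in which some $v_i$ acts as $-1$ is acyclic on $F$.
\bigskip

It suffices to treat each irreducible summand $V'$ of $A\otimes\Q$ separately. Put $A'=A\cap V'$. Let $Z\subset\Hom(A',S^1)$ be the set of characters $\chi$ for which some unitary representation of $\pi^0$, with $A'$ acting by $\chi$, is not acyclic on $F$. This set has three properties.

First, $Z$ is closed. Indeed, given such representations with characters tending to $\chi$, approximate null vectors of the combinatorial Laplacians define a null vector in the Hilbert space ultraproduct, on which $A'$ acts by $\chi$. Second, $Z$ is $\Gamma$-invariant, because $F$ and $\gamma F$ are isotopic. Third, $Z$ contains no non-trivial torsion character. For such a character has a finite orbit, so the induced representation is acyclic by (2), and Claim 2 applies.

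We look for $v\in A'$, $v\ne0$, with
\begin{equation}
\chi(v)\neq-1\quad\hbox{for all }\chi\in Z .
\end{equation}
If $A'$ has rank one, a generator will do. Otherwise $\Gamma$ has infinite image in $GL(A')$, and we use the equidistribution theorem of He and de Saxc\'e [HS] in the following qualitative form:

\begin{quote}
Let $\mu$ be a finitely supported probability measure on $GL_d(\Z)$, $d\ge2$. Suppose that its support generates a group which is irreducible on $\Q^d$ and has connected semisimple Zariski closure. Let $E\subset\R^d$ be the space of vectors with bounded orbit. Then for each $a\in\Z^d\setminus0$ and $\delta>0$ there is a $q$ with this property: if $x\in\R^d/\Z^d$, and the $a$-th Fourier coefficient of $\mu^{*l}*\delta_x$ has modulus at least $\delta$ for infinitely many $l$, then $x$ is the sum of a torsion point of order at most $q$ and a vector in $E$ of norm at most $q$.
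\end{quote}

We apply this to the action of $\Gamma$ on $\Hom(A',S^1)$. As $Z$ is closed and proper, some trigonometric polynomial of mean $1$ has modulus at most $1/2$ on $Z$. So there are finitely many non-zero frequencies and a $\delta>0$ such that every probability measure on $Z$ has a Fourier coefficient of modulus at least $\delta$ at one of these frequencies. Since $Z$ is invariant, the conclusion above holds for all points of $Z$ with one integer $q$.

The subspace $E$ is proper, because the image of $\Gamma$ is infinite. The symmetric convex set
$$\{v\in V'_\R\ :\ |\xi(v)|<1/2\ \hbox{ for all }\xi\in E\hbox{ with }\|\xi\|\le q\}$$
therefore has infinite volume. By Minkowski's theorem it contains a non-zero $v\in q!\,A'$, and this $v$ satisfies (3). The translates $\gamma v$ satisfy (3) too, and they span $V'$.

Finally, let $v$ satisfy (3). In an irreducible unitary representation of $\pi^0$ with $v=-1$, the central subgroup $A'$ acts by a character outside $Z$. So the combinatorial Laplacian of $F$ is invertible in every irreducible representation of $C^*_{\max}(\pi^0)/(v+1)$. It is then invertible over this algebra, and hence in all its representations. This proves Claim 3.

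\claim 4 Let $v$ be one of the $v_i$, and let $x\in H^2(\pi^0/\langle v\rangle,\R)$. Then $\int_F{\rm td}(F)\,e^{\varepsilon x}=0$ for all real $\varepsilon$.
\bigskip

Represent $x$ by a normalized real cocycle $c$. Let $\UU$ be the Hilbert space of functions $f$ on $\pi^0$ which satisfy $f(vh)=-f(h)$ and are square summable modulo $\langle v\rangle$. The formula
$$(\rho_\varepsilon(g)f)(gh)=e^{2\pi i\varepsilon c(g,h)}f(h)$$
defines a projective unitary representation with multiplier $e^{2\pi i\varepsilon c}$, and $\rho_\varepsilon(v)=-1$.

Restrict the universal cover of $X^0$ to $F$, and let $g_{ij}\in\pi^0$ be its transition functions on a finite good covering. Choose smooth real functions $h_{ij}$ and real $1$-forms $a_i$ with
$$h_{ij}+h_{jl}-h_{il}=c(g_{ij},g_{jl}),\qquad a_j-a_i=dh_{ij}.$$
The transition functions $e^{-2\pi i\varepsilon h_{ij}}\rho_\varepsilon(g_{ij})$ and the local connections $d-2\pi i\varepsilon a_i$ define a Hilbert bundle $\UU_\varepsilon$ on $F$ with a unitary connection of scalar curvature. Its $L^2$-sections are those of a line bundle on the $\pi^0/\langle v\rangle$-cover of $F$, on which the deck group acts projectively. By Atiyah's $L^2$-index theorem, in the projective form of [G, 2.3], the operator $\bar\partial+\bar\partial^*$ with coefficients in $\UU_\varepsilon$ has von Neumann index $\int_F{\rm td}(F)e^{\pm\varepsilon x}$. The sign depends only on conventions.

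Suppose that this polynomial is not zero. Then the operator has null vectors $s_\varepsilon$ of $L^2$-norm one for a sequence $\varepsilon\to0$. In our trivializations it is a matrix differential operator tensored with the identity of $\UU$, and its coefficients converge. Elliptic estimates thus bound all derivatives of the $s_\varepsilon$ uniformly.

On the ultrapower of $\UU$ the $\rho_\varepsilon$ define a true unitary representation of $\pi^0$, with $v=-1$. By the uniform bounds, the $s_\varepsilon$ define a smooth harmonic form of norm one with values in this representation. This contradicts Claim 3 and (b), and proves Claim 4.

\bigskip
Write $u=\sum u_iv_i$ on $X^0$. The $u_i$ are homomorphisms $\pi^0\to\R$ with $u_i(v_j)=\delta_{ij}$. Put $I=\{1,\dots,r\}$, and let $u_J$ be the product of the $u_i$ with $i\in J\subset I$. Every real algebraic representation $W$ of $G$ gives a local system on $B$ which is trivial on $X^0$. Let $\RR\subset H^*(X^0,\R)$ be the algebra spanned by the coordinates of the classes in $H^*(B,W)$, for all such $W$.

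\claim 5 If $y\in\RR$ and $J\neq I$, then $\int_Fy\,u_J=0$.
\bigskip

Let $q=|J|$, and let $y$ be a coordinate of $\hat y\in H^{2m-q}(B,W)$. The vector $\int_F\hat y\,u^q\in W\otimes\Lambda^qV$ is $\Gamma$-invariant, because $F$ and $\gamma F$ are homologous. Since $G$ is reductive, it suffices to show that every invariant linear form $\ell$ kills this vector.

Let $\lambda\in H^2(X,\R)$ be the pull-back of the Bergman class of $\Gamma\backslash D$. It comes from $H^2(\Gamma,\R)$, hence from $B$. Integration along the fibres of $X\to S$ gives
$$\int_X\lambda^k\,\ell(\hat y\,u^q)=\int_S\lambda^k\cdot\int_F\ell(\hat y\,u^q),\qquad \int_S\lambda^k>0.$$
The integrand on the left lies in the summand $H^{2n-q}(B,\Lambda^qV^*)$ of (1). This group is zero, as $q<r$. Claim 5 follows.

\bigskip
We can now finish. Decompose $K=c_1(K_X)$ and $\eta$ according to (1):
$$K=K_0+K_1+K_2,\qquad\eta=\eta_0+\eta_1+\eta_2 .$$
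The classes $\eta_1$ and $\eta_2$ vanish on spheres, and $\pi_2(X)\to\pi_2(B)$ is onto. So $\eta_0$ comes from $H^2(Q,\R)$. Note also that $V^*\cong V$, by Claim 1.

Let $R_0\subset\RR$ be the subalgebra generated by $\eta_0$ and the coordinates of the classes in $H^1(B,V)$. Let $R$ be the algebra generated by $R_0$ and the $u_i$. Then $\eta\in R$, and on $X^0$ we have
$$K_1=\sum_j\alpha_ju_j,\qquad K_2=\sum_{i<j}c_{ij}u_iu_j,\qquad \alpha_j\in R_0,\quad c_{ij}\in\R .$$

Take $y\in R_0$ and $i\notin J$, with $y\,u_J$ of degree $2m-2$. Then $y\,u_J$ is a polynomial in classes from $H^2(\pi^0/\langle v_i\rangle,\R)$. Now $K|_F=-c_1(F)$, so polarizing the coefficient of $\varepsilon^{m-1}$ in Claim 4 gives $\int_FK\,y\,u_J=0$. By Claim 5 the same holds with $K_0$ in place of $K$. Since $(K_1+K_2)u_I=0$, we obtain
\begin{equation}
\int_F(K_1+K_2)\,x=0\qquad\hbox{for all }x\in R .
\end{equation}

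As $\int_F\eta^m>0$, Claim 5 shows that $\int_Fy\,u_I\ne0$ for some $y\in R_0$. Taking $x=y\,u_{I\setminus\{i,j\}}$ in (4) gives $c_{ij}=0$. Taking $x=y'u_{I\setminus\{j\}}$ then gives $\int_F\alpha_j\,y'u_I=0$ for every $y'\in R_0$. With Claim 5 this yields
\begin{equation}
\int_F\alpha_j\,x=0\qquad\hbox{for all }x\in R .
\end{equation}

By (1), the coordinates of the classes in $H^1(X,V)$ lie in $R$. Their restrictions span a Hodge substructure of $H^1(F,\R)$. Indeed, the Hodge decomposition of $V_\C$ is constant along $F$, so in an adapted flat frame each coordinate of a pure class has type $(1,0)$ or $(0,1)$ on $F$. Write $\alpha_j|_F={\rm Re}\,\sigma$ for a holomorphic $1$-form $\sigma$. Then ${\rm Im}\,\sigma$ is the restriction of an element of $R$, and (5) gives
$$\int_Fi\sigma\wedge\bar\sigma\wedge\eta^{m-1}=0.$$
The class $\eta|_F$ is nef, and it exceeds some K\"ahler class $\omega_F$ by a pseudoeffective class. So this integral is at least $\int_Fi\sigma\wedge\bar\sigma\wedge\omega_F^{m-1}$, and $\sigma=0$. We have shown that
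$$K|_F=K_0|_F .$$

Let $\omega$ be a K\"ahler class on $X$, and let $m-r/2<j\le m$. On $X^0$, the class $K_0^j\,\omega^{m-j}$ is a sum of terms $y\,u_J$ with $y\in\RR$ and $|J|\le2(m-j)<r$. By Claim 5, $\int_FK^j\omega^{m-j}=0$. Thus the nef canonical bundle of a general fibre of $X\to S$ has numerical dimension at most $m-r/2$. The same bound holds for its Kodaira dimension, and the easy addition formula gives
$$\kappa(X)\le(m-r/2)+k=n-r/2 .$$
\qed

\pf (of Proposition 4) By abundance, the Iitaka fibration of $X$ is a morphism, and its general fibre $F$ has torsion canonical bundle. By the Beauville--Bogomolov theorem, a finite cover of $F$ is the product of an abelian variety and a simply connected manifold. The given class $\eta$ is big on $F$ and vanishes on $\pi_2$. So the second factor is a point, and $\eta$ is non-degenerate on the lattice of the first.

Since $\eta$ comes from $\pi=\pi_1(X)$, this lattice injects into $\pi$. The torsion free group $\pi_1(F)$ then injects as well, and its image is normal. Its translation subgroup $A$ is characteristic, hence normal in $\pi$.

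We check that $A$ injects into the profinite completion of $\pi$. Let $\hat\pi$ be the central extension of $\pi$ by $\R$ defined by $\eta$. Choose a section $s:A\to\hat\pi$ with $s(a)s(b)=s(a+b)+\frac12\eta(a,b)$, where the central factor is written additively. Then
$$g\,s(a)\,g^{-1}=s(ga)+\varphi_g(ga)$$
defines a cocycle $\varphi:\pi\to\Hom(A,\R)$, with $\varphi_b=\eta(b,\cdot)$ for $b\in A$. By non-degeneracy we obtain a cocycle $\pi\to A\otimes\R$ extending the inclusion of $A$. This condition is affine and defined over $\Q$, so the cocycle can be chosen rational. It defines a homomorphism from $\pi$ to a residually finite group $\frac1NA\rtimes GL(A)$, which is injective on $A$.

Pass to the finite cover on which $\pi$ acts trivially on $A/3A$. Then $F$ is an abelian variety whose fundamental group injects into the algebraic fundamental group of $X$. In this situation [Ko, Theorem 6.3] says that a finite \'etale cover of $X$ is birational, compatibly with the fibration, to an abelian scheme $p:\cA\to B$ over a proper base. We rename this cover $X$. We may assume that $B$ is smooth and projective and, after a further cover, that
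$$\cA=B\times_M\cP ,$$
where $\cP\to M$ is the universal family over a fine moduli space of polarized abelian varieties with level structure. The image of $\cA$ in $\cP$ is projective and contains no rational curves. So the induced map $X\to\cP$ is a morphism.

As $X$ is smooth and minimal, $\cA\dashrightarrow X$ is a birational contraction, and the divisors it contracts have positive discrepancy over $X$. Let $H$ be the strict transform on $\cA$ of a general very ample divisor of $X$. For small rational $\varepsilon>0$, $X$ is the log canonical model of $(\cA,\varepsilon H)$.

A curve in a fibre of $\cA\to\cP$ has the form $C\times\{a\}$, with $C$ in a fibre of $B\to M$. It is homologous to $C\times\{0\}$. Hence $K_\cA\equiv p^*K_B$ and $H\equiv p^*H_B$ over $\cP$, where $H_B$ is the restriction of the class of $H$ to the zero section. Restricting to a general fibre, we see that $H_B$ and $K_B+\varepsilon H_B$ are big over $M$. So we may replace $H_B$ by an effective $\Q$-divisor, and decrease $\varepsilon$ until $(B,\varepsilon H_B)$ is klt. By [BCHM, Theorem 1.2] this pair has a log canonical model $Y$ over $M$. Put $X'=Y\times_M\cP$.

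On a common resolution of $\cA$, $X$ and $X'$, write the pull-backs of $K_\cA+\varepsilon H$ and $p^*(K_B+\varepsilon H_B)$ as $L+E$ and $L'+E'$. Here $L$ and $L'$ are pulled back from divisors on $X$ and $X'$ which are ample over $\cP$. The divisors $E$ and $E'$ are effective, and exceptional over $X$ and $X'$ respectively. We have $L+E\equiv L'+E'$ over $\cP$. The negativity lemma, applied over $X$ and over $X'$, gives $E=E'$. Thus $L\equiv L'$ over $\cP$, so the two morphisms from the resolution contract the same curves, and $X\cong X'$.

Therefore $X$ is an abelian scheme over $Y$. The variety $Y$ is smooth because $X$ is, and $\dim Y=\kappa(X)$. \qed

\parindent0cm
\parskip4pt
\centerline{\Large\bf Bibliography}
\vspace{0.4cm}

[BCHM] Birkar, C., Cascini, P., Hacon, C., McKernan, J.: {\it Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010)

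[CG] Cheeger, J., Gromov, M.: {\it $L_2$-cohomology and group cohomology}, Topology 25 (1986)

[CH] Chen, J.A., Hacon, C.: {\it Pluricanonical maps of varieties of maximal Albanese dimension}, Math. Ann. 320 (2001)

[CKSW] Corr\^ea, M., Koll\'ar, J., Schreieder, S., Wang, B.: {\it Invisible singularities in complex algebraic geometry}, arXiv:2608.10973 (2026)

[D] Deligne, P.: {\it Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971)

[FQ] Friedman, R., Qin, Z.: {\it On complex surfaces diffeomorphic to rational surfaces}, Invent. Math. 120 (1995)

[G] Gromov, M.: {\it K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991)

[HJL] Hu, Z., Ji, Y., Liu, K.: {\it Log abundance via pluricanonical nonvanishing}, arXiv:2612.25116 (2026)

[HS] He, W., de Saxc\'e, N.: {\it Semisimple random walks on the torus}, Preprint (2022)

[Kd] Kodaira, K.: {\it On homotopy K3 surfaces}, Essays on Topology and Related Topics, Springer Verlag (1970)

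[Ko] Koll\'ar, J.: {\it Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. 113 (1993)

[OAI] OpenAI: {\it Log abundance in characteristic zero}, Preprint, 24 September 2026

[OT] Okonek, Ch., Teleman, A.: {\it Seiberg--Witten invariants and the Van de Ven conjecture}, Preprint (1995)

[PS] Popa, M., Schnell, C.: {\it Kodaira dimension and zeros of holomorphic one-forms}, Ann. of Math. 179 (2014)

[R] R\u asdeaconu, R.: {\it The Kodaira dimension of diffeomorphic K\"ahler 3-folds}, arXiv:math/0411139 (2004)

[S] Simpson, C.: {\it Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992)

[Wu] Wu, J.: {\it On the symplectic deformation invariance of Kodaira dimension for threefolds}, arXiv:2611.37066 (2026)

[Z] Zucker, S.: {\it Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979)

\end{document}
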